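\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Pl}{\mathrm{Pl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\half}{\tfrac12}
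\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Central values in $p$-adic families]{Non-vanishing of central $L$-values in $p$-adic families on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a positive proportion of the central values of standard $L$-functions are nonzero in the $p$-adic tower of automorphic forms on a definite unitary group. The result holds for every rank, every CM field, every regular weight and every odd prime $p$, provided that a positive proportion of the root numbers equal $+1$.

This proviso is automatic if some prime above $p$ does not split in the CM extension. In that case the forms with nonzero central value are Zariski dense in the $p$-adic Hecke algebra, and they have positive density in every congruence class modulo $p$. The main step is a sharp bound for a mollified second moment in arbitrary rank, which we obtain from the doubling method and a count of isotropic subspaces.
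\end{abstract}
\maketitle

\section{Introduction}
Much of the interest in $p$-adic families of automorphic forms comes from the $L$-values that they carry. For unitary groups, Eischen, Harris, Li and Skinner interpolated such values over Hida families by the doubling method, assuming that $p$ splits in the CM field \cite{EHLS}. Eischen and Mantovan developed $p$-adic automorphic forms and differential operators over the $\mu$-ordinary locus in order to free this theory from splitting conditions \cite{EM}. Graham, van Hoften and Howe have since interpolated the differential operators on $\mu$-ordinary Igusa varieties \cite{GHH}, and Kings and Sprang have constructed $p$-adic Hecke $L$-functions at non-ordinary primes \cite{KS}.

For arithmetic applications one must also know that the values being interpolated are not zero. This is most difficult at the center of a self-dual functional equation. Following Greenberg \cite{Gr}, one expects the central value to be generically nonzero in a $p$-adic family unless the root number forbids it. The present paper addresses this question for the family of all forms of a given tame level on a unitary group of any rank, with no ordinarity or splitting condition at $p$.

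For $\GL_2$, positive proportions of non-vanishing go back to Iwaniec and Sarnak \cite{IS} and Kowalski and Michel \cite{KM}; Balkanova and Frolenkov treat prime power level \cite{BF}. For recent work on $\GL_3$, see \cite{WW} and its references. In general rank, Blomer bounds a second moment on $\GL_n$ up to an $\epsilon$-power of the level \cite{Bl}, and Tsuzuki finds forms of large level with nonzero $L$-values \cite{Ts}. The preprint \cite{SO} obtains non-vanishing for definite orthogonal pairs from an equidistribution theorem for periods. Jiang and Zhang formulate a conjecture on non-vanishing twists for unitary groups and prove it in small rank \cite{JZ}. Eischen \cite{Ei} and Januszewski \cite{Jan} use $p$-adic $L$-functions to pass from a known nonzero value to almost all twists. None of these gives a positive proportion in unbounded rank.

\subsection{Main results and plan of the paper}
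Let $F/F_0$ be a CM extension and $G$ a totally definite unitary group in $n$ variables. Fix an odd prime $p$, a tame level and a regular weight. Let $L(s,\pi)$ be the standard $L$-function, twisted by a fixed character so as to be conjugate-symplectic, and let $\varepsilon(\pi)=\pm1$ be its root number. The weight may lie in any position relative to the infinity type of that character. We write $\PP_m$ for the proportion among the forms of principal level $p^m$, counted by dimension.

\begin{thm}[Rough form of Theorem \ref{main}]\label{intro1}
There is a constant $c>0$ such that, as $m\to\infty$,
\[\PP_m\big(L(\half,\pi)\neq0\big)\geq c\,\PP_m\big(\varepsilon(\pi)=1\big)^2-o(1).\]
The same inequality holds inside every subfamily that is stable under anticyclotomic twists of $p$-power order and conductor.
\end{thm}

\begin{thm}[Rough form of Theorem \ref{dense}]\label{intro2}
Suppose that some prime of $F_0$ above $p$ does not split in $F$. Then for every nonzero element $\tau$ of the $p$-adic Hecke algebra,
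\[\liminf_{m\to\infty}\ \PP_m\big(\tau(\pi)\ne0\text{ and }L(\half,\pi)\neq0\big)>0.\]
\end{thm}

Taking $\tau=1$ gives a positive proportion of nonzero central values. Taking an idempotent gives a positive proportion in each congruence class modulo $p$. For general $\tau$, the theorem shows that the points with $L(\half,\pi)\ne0$, in any one regular weight, are Zariski dense. If $F_0=\Q$, the unramified primes covered by Theorem \ref{intro2} are exactly those at which the Shimura varieties of signature $(a,b)$ with $a\neq b$ and $ab\ne0$ have no ordinary points.

Section \ref{prelim} recalls the doubling method and computes the local factors at $p$. Section \ref{count} estimates mean values of Hecke operators by counting isotropic subspaces. Section \ref{moment} bounds the mollified second moment, and Section \ref{families} proves the main theorems.

\subsection{Difficulties arising in higher rank}
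The approximate functional equation has length $Q\asymp p^{mn[F_0:\Q]}$. Hecke operators are nearly orthogonal in our family only up to length $Q$, so a direct argument leaves no room for a mollifier. We express the second moment as the mean square of a Siegel Eisenstein series on $U(n,n)$ over a translate of $G\times G$. The part of the series coming from lengths near $Q$ lies in $L^{2+\theta}$ for some $\theta>0$. This allows us to use equidistribution of the translates, and then Langlands' Plancherel formula. In the first moment, root numbers and congruence classes are handled by averaging over twists, which preserve both.

Several of the tools have a history. For $n=1$, the link between second moments and equidistribution for Eisenstein series appears in \cite{DFI,Te}, and Jana uses another degenerate Eisenstein series for a second moment on $\GL_n\times\GL_n$ \cite{Ja}. The equidistribution argument follows \cite{COU}. Averaging over anticyclotomic twists is Rohrlich's idea \cite{Ro}, and we handle smooth cutoffs as Green and Tao do in \cite[Appendix D]{GT}.

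Our results fall short of the expectation that almost all forms with $\varepsilon(\pi)=1$ have nonzero central value. They also do not apply to an individual ordinary or $\mu$-ordinary subfamily of density zero.

\section{Preliminaries and Background}\label{prelim}
\subsection{Notation and conventions}
Put $d=[F_0:\Q]$. Let $\A$ be the adeles of $F_0$, let $\eta$ be the quadratic character of $F/F_0$, and let $|\cdot|$ be the normalized absolute value on the ideles of $F$ and on each $F_v=F\otimes F_{0,v}$. We fix the following data:
\begin{itemize}
\item a totally definite Hermitian space $V$ of dimension $n$ over $F$, with unitary group $G$, and an $\CO_F$-lattice $L\subset V$;
\item a unitary Hecke character $\chi$ of $F$ with $\chi|_{\A^\times}=\eta^n$;
\item an irreducible representation $V_\lambda$ of $G_\infty=G(F_0\otimes\R)$ with regular highest weight;
\item an odd prime $p$ and a compact open subgroup $K^p=\prod_{v\nmid p\infty}K_v$.
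\end{itemize}
For $m\ge1$, let $K_m\subset G(F_0\otimes\Q_p)$ be the principal congruence subgroup of level $p^m$ with respect to $L$. Choose a finite set $\Sigma$ of finite places, containing those above $2p$, outside which $F/F_0$ and $\chi$ are unramified, $L_v$ is self-dual and $K_v$ is its stabilizer. Finite places outside $\Sigma$ are called \emph{good}. The letters $\fa,\fm$ denote integral ideals of $F$ prime to $\Sigma$. We give $[G]=G(F_0)\backslash G(\A)$ volume $1$, and $K_v$ volume $1$ for good $v$.

The letters $A$ and $c$ denote large and small positive constants that depend only on these data and may change from line to line. Implied constants may also depend on an arbitrary $\epsilon>0$ and on the parameter $\delta$ of Section \ref{moment}.

\subsection{Automorphic forms in the $p$-adic tower}
Let $\CA_m$ be the $V_\lambda$-isotypic part of $L^2([G])^{K^pK_m}$. Since $K_1$ is torsion-free, $G(F_0)$ meets every conjugate of $G_\infty K^pK_1$ trivially. Hence $\CA_m$ is a multiple of the regular representation of $K_1/K_m$, and $\dim\CA_m\asymp p^{mdn^2}$. For a function $\phi$ of automorphic representations, put
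\[\EE_m(\phi)=\frac1{\dim\CA_m}\sum_\pi\dim\CA_m[\pi]\,\phi(\pi),\qquad\|\phi\|_m^2=\EE_m(|\phi|^2),\]
and let $\PP_m$ be the corresponding probability measure.

We use the following consequence of the endoscopic classification \cite{Mok,KMSW} and of \cite{Car}; see \cite[\S1.2]{GI} for the foundations on which the classification rests. \emph{If $\pi_\infty\cong V_\lambda$, then $\pi$ is tempered at all places, and its base change $\Pi$ to $\GL_n/F$ is an isobaric sum of conjugate self-dual cuspidal representations of sign $(-1)^{n-1}$.} Regularity of $\lambda$ is what excludes the non-generic parameters.

Put $L(s,\pi)=L(s,\Pi\otimes\chi)$, with the archimedean factor $L_\infty(s)$ omitted. That factor depends only on $\lambda$ and $\chi$. The function $C(\pi)^{s/2}L_\infty(s)L(s,\pi)$ is entire and bounded in vertical strips, and $s\mapsto1-s$ multiplies it by $\varepsilon(\pi)$. If $\pi$ occurs in some $\CA_m$, the prime-to-$p$ part of the conductor $C(\pi)$ is bounded.

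\subsection{Anticyclotomic twists}
Let $\Gamma\cong\Z_p^d$ be the maximal torsion-free quotient of
\[U(1)(F_0)\backslash U(1)(\A_f)/\textstyle\prod_{v\nmid p}U(1)(\CO_{F_0,v}).\]
The map $U(1)(\CO_{F_0}\otimes\Z_p)\to\Gamma$ has finite kernel and cokernel. So it is injective on the subgroup $U_j$ of elements congruent to $1$ modulo $p^j$, for $j\ge1$. Let $\Xi$ be the group of characters of $\Gamma$ of finite order, and $\Xi_j$ the subgroup trivial on $U_j$. We write $\pi\otimes\xi$ for the twist by $\xi\circ\det$. Twisting by $\Xi_m$ preserves $\PP_m$.

Composition with $x\mapsto x/\bar x$ identifies $\Xi_j$ with a group of ray class characters of $F$ modulo $p^j$. A \emph{$j$-class} is a maximal set of ideals on which every $\xi\in\Xi_j$ is constant.

\begin{lem}\label{classes}
Let $j=\lfloor m/2\rfloor$ with $m$ large.
\begin{enumerate}
\item An ideal $\fa$ with $\N\fa\le p^{cm}$ lies in the trivial $j$-class if and only if $\fa=\bar\fa$.
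\item For $1\le X\le p^{2dnm}$, each $j$-class contains $O(X^{1-c})$ ideals of norm at most $2X$.
\end{enumerate}
\end{lem}
\begin{proof}
An ideal with $\fa=\bar\fa$ comes from $F_0$, so its class is trivial. Conversely, suppose that the class of $\fa$ is trivial. For a fixed integer $e\geq1$ we can write $\fa^e=(\alpha)$ with $\alpha/\bar\alpha\in U_j$. Then $p^j$ divides $\alpha-\bar\alpha$, whose norm is at most $4^d\N\fa^e$. For small $c$ this forces $\alpha=\bar\alpha$.

For $i\le j$ and nontrivial $\xi\in\Xi_i$, the convexity bound for Hecke $L$-functions gives $\sum_{\N\fa\le2X}\xi(\fa)\ll p^{Ai}X^{1-c}$. The count in (2) is thus $\ll Xp^{-i}+p^{Ai}X^{1-c}$. Take $p^i$ to be about a small power of $X$.
\end{proof}

\subsection{The doubling method}\label{doubling}
Our references are \cite{PSR,LR,Ya}. Let $\bG=U(V\oplus V^-)$, with the embedding $\iota:G\times G\to\bG$, and let $\bP$ be the stabilizer of the diagonal subspace $\Delta$. Its modulus character is $|\det_\Delta|^n$. As $V$ is anisotropic,
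\[\bP(F_0)\backslash\bG(F_0)=\iota(G(F_0),1).\]
Fix a Borel subgroup $\bB\subset\bP$ and a maximal compact subgroup $\bK$ with $\bG(\A)=\bB(\A)\bK$. We take $\bK_\infty=\iota(G_\infty\times G_\infty)$, and $\bK_v$ the stabilizer of $L_v\oplus L_v$ at good $v$. The \emph{height} is $H(bk)=|\det_\Delta b|^{-1}$ for $b\in\bP(\A)$ and $k\in\bK$.

Let $I(s)$ be the space of smooth functions with $\Phi(bg)=\chi(\det_\Delta b)|\det_\Delta b|^{s+n/2}\Phi(g)$. For tempered $\pi_v$, the local zeta operator
\[Z_v(\Phi)=\int_{G(F_{0,v})}\Phi(\iota(g,1))\pi_v(g)\,dg\]
converges absolutely when $\re s>-\half$. For $\re s=0$, the map $\Phi\mapsto\Phi(\iota(\cdot,1))$ is a fixed multiple of an isometry from $I_v(s)$ into $L^2(G(F_{0,v}))$.

For $g$ in the restricted product over the good places, write $\iota(g,1)=bk$, and let $\fd(g)$ be the ideal generated by $\det_\Delta b$. It is integral, and is called the denominator of $g$. Define spherical Hecke operators
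\[T(\fa)=\chi(\fa)\,\N\fa^{-(n-1)/2}\,1_{\{\fd(g)=\fa\}}.\]
We identify a Hecke operator with its eigenvalue, a function of $\pi$. The unramified computation says that
\begin{equation}\label{unram}
\sum_\fa\frac{T(\fa)}{\N\fa^{1/2+s}}=\frac{L^\Sigma(\half+s,\pi)}{b(s)},\qquad b(s)=\prod_{i=1}^nL^\Sigma(2s+i,\eta^i).
\end{equation}
Let $D_v(s)$ be the Euler factor of this series at $v$. Twisting $\pi$ by $\xi$ multiplies $T(\fa)$ by $\xi(\fa)$, and likewise for local unramified twists. On tempered representations, \eqref{unram} gives $T(\fa)\ll\N\fa^\epsilon$.

Let $\EE_\Pl$ and $\|\cdot\|_\Pl$ refer to the product of the spherical Plancherel measures at the good places. This measure is supported on tempered representations, and $\|T\|_\Pl$ is the $L^2$-norm of $T$ as a function on the group. So the $T(\fa)$ are orthogonal, $\EE_\Pl T(\fa)=0$ for $\fa\ne\CO_F$, and $\{\fd(g)=\fa\}$ has volume $\ll\N\fa^{n-1+\epsilon}$. If $v=\fp\bar\fp$ splits, then $T(\bar\fp)=\overline{T(\fp)}$ and
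\begin{equation}\label{Tp}
\|T(\fp)\|_\Pl^2=1+\N v^{-1}+\dots+\N v^{1-n}.
\end{equation}

\subsection{Local factors at $p$}\label{local}
Let $\fg$ be the Lie algebra of $G$, and $\fg_0\subset\fg(F_0\otimes\Q_p)$ the lattice of elements preserving $L\otimes\Z_p$. We parametrize the unipotent radical opposite to $\bP$ by $X\mapsto u(X)$, $X\in\fg$, so that $\iota(g,1)\in\bP\,u(X)$ exactly when $X$ is the Cayley transform $(g-1)(g+1)^{-1}$. This transform identifies $K_m$ with $p^m\fg_0$. For $g\in K_m$, the $\bP$-component $b$ of $\iota(g,1)$ has $\det_\Delta b\equiv1$ modulo $p^m$.

Fix a nontrivial additive character $\psi$ of $\A/F_0$ and an integer $r\ge1$, and let $m$ be large. The characters of the abelian group $K_{m-r}/K_m$ are
\[e_\beta(X)=\psi(\tr\beta X),\qquad\beta\in p^{-m}\fg_0^\vee/p^{r-m}\fg_0^\vee.\]

\begin{defi}
The character $e_\beta$ is \emph{$r$-stable} if $\beta$ is invertible and $\det\beta'/\det\beta\equiv1$ modulo $p$ for every $\beta'$ in the coset of $\beta$. A representation is \emph{$r$-stable} if it contains such a character.
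\end{defi}

The determinant vanishes only on a set of measure zero, and all $e_\beta$ occur equally often in $\CA_m$. Hence $\PP_m(\pi\text{ is $r$-stable})\to1$ as $r\to\infty$, uniformly for large $m$.

\begin{prop}\label{stable}
Fix $r$, and let $m$ be large. If $\pi$ occurs in $\CA_m$ and contains an $r$-stable $e_\beta$, then $L_v(s,\pi)=1$ for $v\mid p$, and $C(\pi)\asymp_rp^{2dnm}$. If moreover $\xi\in\Xi_m$ and $e_{\beta'}=e_\beta\cdot(\xi\circ\det)$ is $r$-stable, then
\[\varepsilon(\pi\otimes\xi)=\varepsilon(\pi)\prod_{v\mid p}\eta_v(\det\beta'/\det\beta).\]
In particular, twisting by $\Xi_{\lfloor m/2\rfloor}$ preserves $r$-stability and the root number of an $r$-stable $\pi$.
\end{prop}
\begin{proof}
Let $v\mid p$, and let $\omega_{\pi_v}$ be the central character. We recall two properties of the normalized intertwining operator $M^*(s):I_v(s)\to I_v(-s)$ from \cite{LR,HKS,KuS}. First,
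\[Z_v(M^*(s)\Phi)=\omega_{\pi_v}(-1)\,\gamma_v(\half+s,\pi)\,Z_v(\Phi).\]
Second, $M^*(s)$ multiplies the Fourier transform of $X\mapsto\Phi(u(X))$ at an invertible $\beta$ by
\begin{equation}\label{multiplier}
\kappa_v(s)\,\eta_v(\det\beta/\det\beta_0)\,|\det\beta|_v^{-s}.
\end{equation}
Here $\beta_0$ is a fixed invertible element, and $\kappa_v(s)$ is a monomial in $\N v^{s}$ independent of $\beta$.

Take $\Phi$ supported on $\bP\,u(p^{m-r}\fg_0)$ with $\Phi(u(X))=\overline{e_\beta(X)}$ there. Then $Z_v(\Phi)$ is independent of $s$, and is a nonzero multiple of the projector onto the $e_\beta$-eigenspace. By stability, \eqref{multiplier} is constant on the support of the Fourier transform of $\Phi$. For imaginary $s$ a section is determined by this Fourier transform, so $M^*(s)$ multiplies $\Phi$ by that constant. Therefore $\omega_{\pi_v}(-1)\gamma_v(\half+s,\pi)$ equals \eqref{multiplier}. Since $\pi_v$ is tempered, the two $L$-factors in $\gamma_v$ have no common pole. It follows that $L_v=1$ and that the local conductor is $\asymp|\det\beta|_v$.

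Finally, $\varepsilon(\pi)=\prod_v\gamma_v(\half,\pi)$. At a non-split place prime to $p$, the character $\xi_v$ is trivial. At a split place, $\gamma_v(\half,\pi)$ is a constant times $\omega_{\pi_v}(-1)$. As $\xi$ has odd order, twisting changes no $\omega_{\pi_v}(-1)$. The formula follows.
\end{proof}

\section{Counting Isotropic Subspaces}\label{count}
\subsection{Estimates in the cusp}
Let $\bU$ be the unipotent radical of $\bB$. The diagonal torus of $\bG$ is $(F^\times)^n$, and the positive roots are $e_i\pm e_k$ for $i<k$, and $2e_i$. By reduction theory, each $g\in[\bG]$ has a representative $u\,a(t)\,k$. Here $u\in\bU(\A)$ and $k\in\bG(\A)$ lie in fixed compact sets, and $a(t)$ is an archimedean diagonal element whose entries have absolute values $e^{t_i}$, with $t_1\ge\dots\ge t_n\ge0$. The element $a(t)$ scales the Haar measures of the root groups by $e^{t_i\pm t_k}$ and $e^{t_i}$. Thus $\delta_\bB(a(t))=e^{2\rho(t)}$, where
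\begin{equation}\label{rho}
\rho(t)=\sum_i(n-i+\half)t_i=\frac12\sum_{i<k}|t_i-t_k|+\frac n2\sum_it_i.
\end{equation}
Below, $\gamma$ and $\gamma'$ run over $\bP(F_0)\backslash\bG(F_0)$, the set of maximal isotropic subspaces. Put $N_Y(g)=\#\{\gamma:H(\gamma g)\le Y\}$.

\begin{prop}\label{cusp}
With this notation:
\begin{enumerate}
\item For $Y\ge1$, we have $N_Y(g)\ll Y^{n+1}e^{\rho(t)-t_1/3}$.
\item For $Y\ll1$, the sum of $\big(H(\gamma g)H(\gamma'g)\big)^{-n/2}$ over the pairs $\gamma\ne\gamma'$ with both heights at most $Y$ is $\ll Y^{1/2}e^{(2+\epsilon)\rho(t)}$.
\end{enumerate}
\end{prop}
\begin{proof}
The Bruhat cells $\bP w\bB$ are indexed by the subsets $I\subset\{1,\dots,n\}$ on which $w$ changes signs. The empty set gives a single $\gamma$, of height $\asymp e^{-\sum t_i}$. For $I\ne\emptyset$, let $J$ be its complement, and put
\[j=\#I,\qquad n'=n+1-\min I,\qquad t_I=\sum_{i\in I}t_i,\qquad t_J=\sum_{k\in J}t_k.\]
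Let $E_I(g,s)$ be the sum of $H(\gamma g)^{-s}$ over the cell, for real $s$. Conjugation by $a(t)^{-1}$ keeps compact subsets of $\bU(\A)$ bounded. So $E_I(g,s)$ is at most a constant times its average over $[\bU]$ at $a(t)$, which unfolds to
\[\int_{\bU_w(\A)}H(wu\,a(t))^{-s}\,du.\]
The roots of $\bU_w$ are $e_i-e_k$ for $i\in I$, $k\in J$, $i<k$, together with $e_i+e_k$ for $i\le k$ in $I$.

This is an intertwining integral with parameter $(s-n+i-\half)_i$. By the Gindikin--Karpelevich formula, it converges if $2s>(n+1-x)+(n+1-y)$ for every root $e_x+e_y$ of the form $-w\alpha$ with $\alpha$ a root of $\bU_w$. Take $w$ of minimal length. It moves $J$, in order, to the first $n-j$ positions, and $I$ to the last $j$. Hence one of $x,y$ exceeds $n-j$ and the other is at least $\min I$. So the integral converges for $s>(n'+j)/2$. A change of variables then gives $E_I(g,s)\ll e^{\varphi(s)}$, where
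\[\varphi(s)=\sum_{i\in I,\,k\in J}\max(t_i-t_k,0)+jt_I+s(t_J-t_I).\]
For $n'\le l\le n$, the identity $\max(x,0)=(|x|+x)/2$ and \eqref{rho} yield
\begin{align*}
\varphi\Big(\frac{l+j}2\Big)&=\frac12\sum_{i\in I,\,k\in J}|t_i-t_k|+\frac{n-l}2t_I+\frac l2t_J\\
&\le\rho(t)-\frac l2t_I-\frac{n-l}2t_J.
\end{align*}

For (1), take $l=n'$. If $1\in I$, then $l=n$ and $t_I\ge t_1$. Otherwise $l<n$ and $t_J\ge t_1$. In both cases the last line is at most $\rho(t)-t_1/2$. The cell contributes at most $Y^sE_I(g,s)$ to $N_Y(g)$, and we choose $s=(n'+j)/2+1/(6n)$. The trivial cell contributes at most $1$, and $\rho(t)\geq t_1/2$.

For (2), take $l=n$ and $s=(n+j)/2+\epsilon$. The sum of $H(\gamma g)^{-n/2}$ over the points of the cell of height at most $Y$ is at most $Y^{s-n/2}E_I(g,s)\ll Y^{1/2}e^{(1+2\epsilon)\rho(t)}$. The trivial cell contributes $\ll e^{\rho(t)}$, by \eqref{rho}. In each pair, at least one member lies in a nontrivial cell.
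\end{proof}

\subsection{Translates of $G\times G$}
Write $m=m_0+2m'$ with $m_0\in\{1,2\}$. Let $a\in\bP(F_0\otimes\Q_p)$ act by opposite powers of $p$ on the diagonal and the antidiagonal, so that $a^{-1}u(X)a=u(p^{-2m'}X)$. Put
\[Q=|{\det}_\Delta a|=p^{2dnm'}.\]
Then $\dim\CA_m\asymp Q^n$, and $C(\pi)\asymp_rQ^2$ for $r$-stable $\pi$. Define a probability measure on $[\bG]$ by
\[\nu_m(\phi)=\iint_{[G]\times[G]}\phi(\iota(y,x)a)\,dx\,dy.\]

Let $\bK_1\subset\bK_p$ be the principal congruence subgroup for $L\oplus L$ of a fixed, sufficiently large level $p^l$. Put $\CT\phi(g)=\int_{\bK_1}\phi(gka)\,dk$, with $dk$ a probability measure. We have $\bK_1=\iota(K_l,1)(\bP\cap\bK_1)$ and $a^{-1}(\bP\cap\bK_1)a\subset\bK_1$. Therefore, for right $\bK_1$-invariant $\phi$,
\begin{equation}\label{thicken}
\nu_m(\phi)=\iint\CT\phi(\iota(y,x))\,dx\,dy.
\end{equation}

Extend $\delta_\bB$ to a right $\bK$-invariant function, and consider the absolutely convergent Eisenstein series
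\[\CE(g)=\sum_{\gamma\in\bB(F_0)\backslash\bG(F_0)}\delta_\bB(\gamma g)^{1+\epsilon}.\]
It satisfies $\CE(g)\gg e^{2(1+\epsilon)\rho(t)}$, and each of its archimedean derivatives is $O(\CE)$.

\begin{prop}\label{average}
We have $\nu_m(\CE)\ll Q^{A\epsilon}$. With $\theta=1/n^2$, we have $\nu_m(N_Y^{2+\theta})\ll Y^AQ^\epsilon$ for $Y\ge1$.
\end{prop}
\begin{proof}
By positivity,
\[\CT\CE(g)\ll\int_{\bK_p}\CE(gka)\,dk=\CE(g)\int_{\bK_p}\delta_\bB(ka)^{1+\epsilon}dk.\]
The last integral is $\ll Q^{A\epsilon}$, because $\delta_\bB(ka)\ll Q^A$ and $\int_{\bK_p}\delta_\bB(ka)\,dk=1$. Now use \eqref{thicken} and the compactness of $[G]$. Since $\rho(t)\le n^2t_1/2$, Proposition \ref{cusp}(1) gives $N_Y^{2+\theta}\ll Y^Ae^{2\rho(t)}\ll Y^A\CE$.
\end{proof}

\subsection{Mean values of Hecke operators}
For a spherical Hecke operator $T$ at the good places, define
\[\psi_T=T\otimes\bigotimes_{v\in\Sigma,\ v\nmid p}1_{K_v}\otimes Q^{n/2}1_{K_m}\otimes\overline{\tr V_\lambda},\qquad k_T(x,y)=\sum_{\gamma\in G(F_0)}\psi_T(x^{-1}\gamma y).\]
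The operator with kernel $k_T$ is a multiple of $T$ on $\CA_m$ and vanishes on its orthogonal complement. Hence
\begin{equation}\label{HS}
\iint|k_T|^2=\kappa_m\|T\|_m^2,\qquad\int_{G(\A)}|\psi_T|^2=\kappa_m\|T\|_\Pl^2,\qquad\kappa_m\asymp1.
\end{equation}
The two constants agree because for $T=1$ the sum defining $k_T$ has at most one nonzero term. As $\iota(x,x)\in\bP(\A)$, every nonzero term of $k_T(x,y)$ satisfies
\begin{equation}\label{height}
H\big(\iota(\gamma,1)\,\iota(y,x)a\big)\asymp\N\fd(x^{-1}\gamma y)/Q.
\end{equation}

\begin{prop}\label{short}
Let $Y\ll1$. Suppose that $T$ is supported on $\{\N\fd(g)\le YQ\}$ and that $|T(g)|\le\N\fd(g)^{-n/2}$. Then $\|T\|_m^2=\|T\|_\Pl^2+O(Y^{1/2}Q^\epsilon)$.
\end{prop}
\begin{proof}
Expand $|k_T|^2$ as a sum over $\gamma,\gamma'$. The terms with $\gamma=\gamma'$ integrate to $\int|\psi_T|^2$. By \eqref{height}, the others are bounded by the sum in Proposition \ref{cusp}(2) at $g=\iota(y,x)a$. Integrate using Proposition \ref{average}.
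\end{proof}

\begin{prop}\label{sparse}
Let $2\le Z\le Q^{1/2}$ and $Z\le X\le QZ$. Let $T=\sum w(\fa)T(\fa)\N\fa^{-1/2}$, where $|w|\le1$ and $w$ is supported on the ideals of one $\lfloor m/2\rfloor$-class with $X\le\N\fa\le2X$. Then
\[\|T\|_m^2\ll Q^\epsilon(Z^{-c}+Z^AQ^{-c}).\]
\end{prop}
\begin{proof}
By Lemma \ref{classes}, the sum has $O(X^{1-c})$ terms. So $\|T\|_\Pl^2\ll X^{\epsilon-c}$, and Proposition \ref{short} settles the case $X\le Q/Z$. Suppose that $X>Q/Z$. Then $|\psi_T|\ll Z^A$, and the support of $\psi_T$ has volume $\ll Q^{-n}X^{1-c}X^{n-1+\epsilon}$. Thus $\iint|k_T|\ll Z^AQ^{-c}$. By \eqref{height} and Proposition \ref{average}, we also have $\iint|k_T|^{2+\theta}\ll Z^AQ^\epsilon$. H\"older's inequality and \eqref{HS} finish the proof.
\end{proof}

\section{The Mollified Second Moment}\label{moment}
Fix $\delta>0$, sufficiently small in terms of the constants $A$ and $c$. Put $Z=Q^\delta$ and $z=Q^{\delta^2}$, so that $z^AZ^{-c}$ and $Z^AQ^{-c}$ are negative powers of $Q$. Fix a smooth nonincreasing function $W$ with $W(x)=1$ for $x\le-1$ and $W(x)+W(-x)=1$. Let $\mu(\fm)$ be the Dirichlet inverse of $T(\fa)$ in the Hecke algebra, and define
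\[S(X)=\sum_\fa\frac{T(\fa)}{\N\fa^{1/2}}W\Big(\frac{\log(\N\fa/X)}{\log Z}\Big),\qquad M=\sum_\fm\frac{\mu(\fm)}{\N\fm^{1/2}}W\Big(\frac{\log\N\fm}{\log z}-2\Big).\]
These sums have length at most $XZ$ and $z^3$. On tempered representations, $\mu(\fm)\ll\N\fm^\epsilon$. As a function on the group, $\mu(\fm)$ has $L^1$-norm $\ll\N\fm^A$, and right translation by an element of its support changes heights by a factor $\ll\N\fm^A$. It is important that both cutoffs vary on the scale of a power of $Q$.

\subsection{Moments for the Plancherel measure}
Let $D(s)=\prod D_v(s)$, the product over the good $v$ with $\N v\le Q^2$. For a sum of terms $T(\fa)\mu(\fm)$, let $\CP$ denote the operation of keeping only those with $\fa\fm=\overline{\fa\fm}$.

\begin{prop}\label{model}
For $0<X\le QZ$ and $t\in\R$:
\begin{enumerate}
\item $\|S(X)M\|_\Pl\ll1$.
\item $\|D(it)M\|_\Pl\ll(1+|t|\log Q)^A$ and $\|D(it)\|_\Pl^2\gg\log Q$.
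\item $\|\CP(S(Z^2)M)-\half\|_\Pl\to0$ as $m\to\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
The weights in $S(X)$ and $M$ are functions of $\log\N(\cdot)/\log Q$, which extend to functions in a bounded subset of $C_c^\infty(\R)$. By Fourier inversion,
\begin{equation}\label{fourier}
S(X)=\int_\R\phi_1(u)D\Big(\frac{iu}{\log Q}\Big)du,\qquad M=\int_\R\phi_2(u)D\Big(\frac{iu}{\log Q}\Big)^{-1}du,
\end{equation}
where $\phi_1,\phi_2$ decrease rapidly, uniformly in $X$ and $m$.

Write $D_v(s)=1+c_1x+c_2x^2+\cdots$ with $x=\N v^{-1/2-s}$, and put $y=\N v^{-1/2-w}$. Every $c_i$ has mean zero. We have $c_1=T(\fp)+T(\bar\fp)$ for split $v$, and $c_1=0$ for inert $v$. Put $\Delta_v=|\N v^{-s}-\N v^{-w}|$. For $\re s,\re w\ge0$, temperedness and \eqref{unram} give
\begin{equation}\label{ratio}
\frac{D_v(s)}{D_v(w)}=1+c_1(x-y)+c_2(x^2-y^2)+c_1^2(y^2-xy)+O\Big(\frac{\Delta_v}{\N v^{3/2}}\Big).
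\end{equation}
Hence $\|D_v(s)/D_v(w)\|_\Pl^2=1+O(\Delta_v/\N v)$. Suppose that $s,w$ are imaginary and of size at most $U/\log Q$, where $U\ge2$. Mertens' estimates give $\sum_{\N v\le Q^2}\Delta_v/\N v\ll\log U$, so $\|D(s)/D(w)\|_\Pl\ll U^A$. With \eqref{fourier} and Minkowski's inequality, this proves (1) and the upper bound in (2). By \eqref{Tp}, $\|D(it)\|_\Pl^2$ is at least the product of $1+2/\N v$ over the good split $v$ with $\N v\le Q^2$, which is $\gg\log Q$.

For (3), note that $\CP$ respects Euler products and removes the term $c_1(x-y)$ from \eqref{ratio}. So $\CP(D(s)/D(w))$ is a product of independent factors $1+O(\Delta_v/\N v)$. Its variance is
\[\ll U^A\sum_v\Delta_v^2\,\N v^{-2}\ll U^{A}(\log Q)^{-2}.\]
By \eqref{fourier}, the variance of $\CP(S(Z^2)M)$ tends to $0$.

It remains to find the mean. The Plancherel measure is invariant under unramified twists, so $\CP$ does not change means. Also $\EE_\Pl(T(\fa)\mu(\fm))=0$ unless $\N\fa\ll\N\fm^A$, and $S(Z^2)$ has weight $1$ in that range. The mean is therefore $\EE_\Pl(D(0)M)$. Write $W(x-2)=\int\phi(u)e^{-(1+iu)x}du$ for $x\ge0$, with $\phi$ rapidly decreasing and $\int\phi=1$. Then
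\[\EE_\Pl(D(0)M)=\int\phi(u)\,R\Big(\frac{1+iu}{\log z}\Big)du,\qquad R(w)=\prod_{v\text{ good}}\EE_\Pl\Big(\frac{D_v(0)}{D_v(w)}\Big).\]
By \eqref{Tp} and \eqref{ratio}, the factor at a split $v$ is $1+2\N v^{-1-2w}-2\N v^{-1-w}+O(\N v^{-3/2})$. At an inert $v$ it is $1+O(\N v^{-3/2})$. Thus
\[R(w)=R_0(w)\,\zeta_F(1+2w)/\zeta_F(1+w),\]
where the Euler product $R_0$ converges uniformly for $\re w\ge0$ and each of its factors equals $1$ at $w=0$. So $R((1+iu)/\log z)$ tends to $\half$ and is $\ll(1+|u|)^A$. Dominated convergence proves (3).
\end{proof}

\subsection{An Eisenstein series}
Let $h$ range over a bounded set of smooth functions supported in $[-3,3]$, and put
\[S_h=\sum_\fa\frac{T(\fa)}{\N\fa^{1/2}}\,h\Big(\frac{\log(\N\fa/Q)}{\log Z}\Big).\]
We realize $k_{S_hM}$ as the restriction of a function on $[\bG]$. Define $\Phi_s=\otimes\Phi_{s,v}\in I(s)$ as follows.
\begin{itemize}
\item At a good place, it is the normalized spherical vector.
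\item At $v\in\Sigma$ prime to $p$, it is supported on $\bP\,\iota(K_v,1)$ and equals $1$ on $\iota(K_v,1)$.
\item At $p$, it is supported on $\bP\,u(p^{m_0}\fg_0)$ and equals $1$ on $u(p^{m_0}\fg_0)$.
\item At infinity, $\Phi_s(\iota(g,1))=\overline{\tr V_\lambda(g)}$.
\end{itemize}
Then $\Phi_s=\Phi_0\tilde H^{-s}$ with $\tilde H\asymp H$ on the support, and we may assume that $\bK_1$ fixes every $\Phi_s$. Let $M$ act on $I(s)$ by right convolution through $\iota(\cdot,1)$. Write $h(\log x/\log Z)=\int\hat h(t)x^{-it}dt$. The function $\hat h$ is entire, and for real $t$ and every $k$,
\begin{equation}\label{hhat}
\hat h(t)\ll_k(\log Q)(1+|t|\log Q)^{-k}.
\end{equation}
Put
\[\Psi=\int_\R\hat h(t)\,M\Phi_{it}\,dt,\qquad f(g)=\sum_{\gamma\in\bP(F_0)\backslash\bG(F_0)}\Psi(\gamma g).\]
For $g\in G(F_0\otimes\Q_p)$ and large $m$, we have $\Phi_{s,p}(\iota(g,1)a)=\chi(\det_\Delta a)Q^{s+n/2}1_{K_m}(g)$. It follows that $|f(\iota(y,x)a)|=|k_{S_hM}(x,y)|$, and so
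\begin{equation}\label{restrict}
\|S_hM\|_m^2\asymp\nu_m(|f|^2).
\end{equation}

\begin{prop}\label{L2}
We have $\int_{[\bG]}|f|^2\ll1$.
\end{prop}
\begin{proof}
Let $E(g,s)$ be the Eisenstein series of $M\Phi_s$. Then $f$ is the integral of $E(\cdot,s)$ against $\hat h(-is)$ over a vertical line in the region of convergence. We claim that this line can be moved to $\re s=0$.

Fix $g_f\in\bG(\A_f)$. Up to the factor $\chi(\det_\Delta\iota(x,x))$, the function $E(\iota(y,x)g_f,s)$ is the kernel of convolution by $g\mapsto M\Phi_s(\iota(g,1)g_f)$. This operator factors through a finite-dimensional space of forms of weight $\lambda$, independent of $s$. On each $\pi$ it acts by
\[\frac{L^{\Sigma'}(\half+s,\pi)}{b^{\Sigma'}(s)}\bigotimes_{v\in\Sigma'\cup\infty}Z_v\]
for a finite set $\Sigma'\supset\Sigma$, the $Z_v$ being applied to the translated section. Since $\pi$ is tempered and its $L$-function is entire, this is holomorphic and of polynomial growth in vertical strips in $\re s\ge0$. The shift is therefore valid at every point of $\bG(\A_f)$.

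The inducing character lies in the discrete spectrum of $\GL_n$. By Langlands' spectral decomposition \cite[Chapter VI]{MW}, the integral over $\re s=0$ converges in $L^2([\bG])$, and its squared norm is
\[\ll\int_\R|\hat h(t)|^2\,\|M\Phi_{it}\|^2\,dt,\]
with a constant depending only on the Haar measures. The same applies to its derivatives, so it also converges locally uniformly. It agrees with $f$ on the image of $\bG(\A_f)$, which is dense in $[\bG]$. This proves the claim.

The norm $\|\Phi_{it}\|$ does not depend on $t$. By the isometry recalled in Section \ref{doubling}, and by Proposition \ref{model}(2),
\[\frac{\|M\Phi_{it}\|^2}{\|\Phi_{it}\|^2}=\frac{\|D(it)M\|_\Pl^2}{\|D(it)\|_\Pl^2}\ll\frac{(1+|t|\log Q)^A}{\log Q}.\]
Now apply \eqref{hhat}.
\end{proof}

\subsection{Equidistribution}
Let $L^2_0\subset L^2([\bG])$ be the orthogonal complement of the functions that factor through the determinant. By strong approximation and the uniform spectral gap for $SU(n,n)$ at the places above $p$, matrix coefficients of $\bK_1$-fixed vectors in $L^2_0$ decay at a rate independent of the level away from $p$ \cite{COU,GMO}. For such vectors this gives
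\begin{equation}\label{gap}
\|\CT\phi\|_{L^2}\ll Q^{-c}\|\phi\|_{L^2}.
\end{equation}

\begin{prop}\label{middle}
We have $\|S_hM\|_m\ll1$.
\end{prop}
\begin{proof}
Write $f=\sum_\fm f_\fm$ according to the terms of $M$. Each $f_\fm$ is fixed by an open subgroup of $\bK_f$ that contains $\bK_1$ and has index $\ll Z^A$. The function $f_\fm$ and each of its archimedean derivatives are $\ll Z^AN_Y$, where $Y=Z^A$.

Let $\sigma:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, put $\phi=|f|^2\sigma(\CE/R)$. H\"older's inequality and Proposition \ref{average} give
\[\nu_m(|f|^2-\phi)\le\nu_m(|f|^{2+\theta})^{\frac2{2+\theta}}\,\nu_m(\CE/R)^{\frac\theta{2+\theta}}\ll Z^AQ^{A\epsilon}R^{-c}.\]

Write $\phi=\phi_1+\phi_0$, where $\phi_1$ factors through the determinant and $\phi_0\in L^2_0$. The function $\phi$ is invariant under $\iota(K_v,1)$ at all good $v$, under a fixed open subgroup at $\Sigma$, and under the center at infinity. Only boundedly many characters of the determinant have these invariances. Hence $\sup|\phi_1|\ll\int\phi\ll1$, by Proposition \ref{L2}.

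The function $\phi$ is a sum of $O(Z^A)$ functions $f_\fm\overline{f_{\fm'}}\sigma(\CE/R)$. Each has level of index $\ll Z^A$. By Proposition \ref{cusp}(1), it and its derivatives of bounded order are $\ll(ZR)^A$. Derivatives commute with $\CT$ and with the projection to $L^2_0$. So \eqref{gap} and the Sobolev inequality give $\CT\phi_0\ll(ZR)^AQ^{-c}$ on any fixed compact set. By \eqref{thicken},
\[\nu_m(|f|^2)\ll1+Z^AQ^{A\epsilon}R^{-c}+(ZR)^AQ^{-c}.\]
Take $R$ to be a small power of $Q$ independent of $\delta$, and then $\epsilon$ small. As $\delta$ is small, the right side is bounded. Now use \eqref{restrict}.
\end{proof}

\begin{thm}\label{second}
We have $\|S(X)M\|_m\ll1$ uniformly for $0<X\le QZ$. For each fixed $y>0$, we have $\|(S(Qy)-S(Q))M\|_m\to0$ as $m\to\infty$.
\end{thm}
\begin{proof}
For $X\le QZ^{-2}$, apply Proposition \ref{short} to $z^{-A}S(X)M$ with $Y=z^A/Z$, and then Proposition \ref{model}(1). For larger $X$, the difference $S(X)-S(QZ^{-2})$ has the form $S_h$. For fixed $y$, so does $(\log Z)(S(Qy)-S(Q))$. In both cases $h$ stays in a bounded set, and Proposition \ref{middle} applies.
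\end{proof}

\section{Non-vanishing in $p$-adic Families}\label{families}
\subsection{Averaging over twists}
Put $j=\lfloor m/2\rfloor$. For a function $\phi$ of $\pi$, let $\phi^\natural(\pi)$ be the average of $\phi(\pi\otimes\xi)$ over $\xi\in\Xi_j$.

\begin{prop}\label{first}
We have $\|(S(Q)M)^\natural-\half\|_m\to0$ as $m\to\infty$.
\end{prop}
\begin{proof}
Averaging keeps exactly the terms $T(\fa)\mu(\fm)$ with $\fa\fm$ in the trivial $j$-class. By Lemma \ref{classes}(1), $(S(Z^2)M)^\natural=\CP(S(Z^2)M)$. Propositions \ref{short} and \ref{model}(3) show that this tends to $\half$ in the norm $\|\cdot\|_m$.

In $((S(Q)-S(Z^2))M)^\natural$, fix $\fm$. Then $\fa$ lies in one $j$-class, and $Z\le\N\fa\le QZ$. Split this range dyadically, apply Proposition \ref{sparse}, and use $\mu(\fm)\ll\N\fm^\epsilon$. The norm of the whole sum is $\ll z^AQ^\epsilon(Z^{-c}+Z^AQ^{-c})$, which tends to $0$.
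\end{proof}

\subsection{The main theorem}
\begin{thm}\label{main}
There is a constant $c>0$, depending only on $G$, $L$, $\chi$, $\lambda$, $K^p$ and $p$, with the following property. Let $\CB_m$ be any set of representations occurring in $\CA_m$ that is stable under twisting by $\Xi_{\lfloor m/2\rfloor}$. Then
\[\PP_m\big(\pi\in\CB_m,\ L(\half,\pi)\ne0\big)\ge c\,\PP_m\big(\pi\in\CB_m,\ \varepsilon(\pi)=1\big)^2-o(1)\]
as $m\to\infty$, uniformly in $\CB_m$.
\end{thm}
\begin{proof}
Fix $r$. Let $\CB'$ be the set of $r$-stable $\pi\in\CB_m$ with $\varepsilon(\pi)=1$, and put $\alpha=\PP_m(\CB')$. By Proposition \ref{stable}, $\CB'$ is stable under $\Xi_j$. So Proposition \ref{first} gives
\[\EE_m\big(1_{\CB'}S(Q)M\big)=\alpha/2+o(1).\]
The $\pi$ with $|S(Q)M|\le1/4$ contribute at most $\alpha/4$. By Cauchy--Schwarz and Theorem \ref{second},
\begin{equation}\label{large}
\PP_m\big(\pi\in\CB',\ |S(Q)M|>\tfrac14\big)\ge c\alpha^2-o(1),
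\end{equation}
where $c$ does not depend on $r$.

We now compare $S(Q)$ with the central value. The function $\tilde W(s)=-\int W'(x)Z^{xs}dx$ is entire and even, and $\tilde W(0)=1$. For $\pi\in\CB'$, the functional equation and \eqref{unram} give
\[L(\half,\pi)=\frac2{2\pi i}\int_{(1)}\sum_\fa\frac{T(\fa)}{\N\fa^{1/2+s}}\,B_\pi(s)\,Q^s\,\tilde W(s)\,\frac{ds}s,\]
where
\[B_\pi(s)=\frac{L_\infty(\half+s)}{L_\infty(\half)}\,b(s)\Big(\frac{C(\pi)}{Q^2}\Big)^{s/2}\prod_{v\in\Sigma}L_v(\half+s,\pi).\]
By temperedness and Proposition \ref{stable}, $B_\pi$ is holomorphic for $\re s\ge-1/4$ and decreases rapidly in vertical strips there, uniformly for $\pi\in\CB'$. Moreover $|B_\pi(0)|\gg1$. By Mellin inversion, $B_\pi(s)=\int_0^\infty\beta_\pi(y)y^s\,dy/y$, where $\beta_\pi(y)\ll_{r,k}\min(y^{1/4},y^{-k})$ for every $k$. Therefore
\[L(\half,\pi)=2\int_0^\infty S(Qy)\,\beta_\pi(y)\,\frac{dy}y.\]
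If $L(\half,\pi)=0$, it follows that
\[|S(Q)M|\ll_{r,k}\int_0^\infty\big|(S(Qy)-S(Q))M\big|\min(y^{1/4},y^{-k})\,\frac{dy}y.\]
The right side tends to $0$ in $\|\cdot\|_m$. For $y\le Z$, this follows from Theorem \ref{second} and dominated convergence. For $y>Z$, it follows from the trivial bound $S(Qy)M\ll(Qy)^2$, on taking $k$ large.

Thus the representations in \eqref{large} with $L(\half,\pi)=0$ have measure $o(1)$. Finally, let $r\to\infty$, so that the measure of the representations that are not $r$-stable tends to $0$.
\end{proof}

\subsection{The $p$-adic Hecke algebra}
Fix an isomorphism $\C\cong\bar\Q_p$. Let $\CO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and put $\Lambda=\CO[\![K_1]\!]$. As $K_1$ is uniform, $\Lambda$ is a Noetherian domain and has a skew field of fractions.

Consider the continuous functions on $G(F_0)\backslash G(\A_f)/K^p$ with values in a $K_1$-stable $\CO$-lattice in $V_\lambda^\vee$. As a representation of $K_1$, this space is a sum of finitely many copies, say $N$, of $C(K_1,\CO)$. Its $K_m$-invariants form a lattice in $\mathrm{Hom}_{G_\infty}(V_\lambda,\CA_m)$. The \emph{$p$-adic Hecke algebra} $\TT\subset M_N(\Lambda)$ is the closed $\CO$-algebra generated by the double coset operators at the good places. Each $\pi$ in the tower defines a homomorphism $\tau\mapsto\tau(\pi)$ on $\TT$.

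\begin{thm}\label{dense}
Suppose that some place $v_0\mid p$ of $F_0$ does not split in $F$. For every nonzero $\tau\in\TT$,
\[\liminf_{m\to\infty}\ \PP_m\big(\tau(\pi)\ne0,\ L(\half,\pi)\ne0\big)>0.\]
In particular, the $\pi$ of weight $\lambda$ with $L(\half,\pi)\ne0$ are Zariski dense in $\mathrm{Spec}\,\TT$, and they have positive lower density among those belonging to any given maximal ideal.
\end{thm}
\begin{proof}
By Harris's theorem \cite{Ha}, a nonzero element of $\Lambda$ has a kernel of dimension $O(p^{m(dn^2-1)})$ on the functions on $K_1/K_m$. A matrix over $\Lambda$ can be diagonalized by elementary operations and by multiplying rows and columns by nonzero elements. So a matrix of rank $\varrho$ over the skew field has rank
\begin{equation}\label{rank}
\varrho\dim\mathcal U+O(p^{m(dn^2-1)})
\end{equation}
on tuples from any $\Lambda$-stable space $\mathcal U$ of such functions. We use this for the space of all functions and for the $e_\beta$-eigenspaces of the commuting action of $K_{m-r}$, with $r$ fixed.

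We first replace the set $\{\tau(\pi)\ne0\}$ by one that is stable under twisting. We may enlarge $\CO$ and replace $\tau$ by a nonzero multiple in $\TT$. Do this so that its rank $\varrho\ge1$ is as small as possible. For $\xi\in\Xi$, the function $\tau^\xi(\pi)=\tau(\pi\otimes\xi)$ is again given by an element of $\TT$ of rank $\varrho$, after extending scalars. By minimality, $\tau\tau^\xi$ is zero or has rank $\varrho$. By \eqref{rank}, the sets $\{\tau^\xi(\pi)\ne0\}$ all have density $\varrho/N$, and any two are disjoint or agree up to measure $o(1)$. The $\xi$ for which this set agrees with $\{\tau(\pi)\ne0\}$ thus form a subgroup of finite index. Since $\Xi$ is divisible, that subgroup is all of $\Xi$.

By \eqref{rank} again, $\tau$ and $\tau^\xi$ have the same kernel over the skew field. Choose a matrix $\tau'$ over $\Lambda$ of rank $N-\varrho$ with $\tau\tau'=0$. Then $\tau^\xi\tau'=0$ for every $\xi$. Let
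\[\CB=\{\pi:\tau(\pi\otimes\xi)\ne0\text{ for some }\xi\in\Xi\}.\]
This set is stable under $\Xi$, and it contains $\{\tau(\pi)\ne0\}$. The image of $\tau'$ involves only representations outside $\CB$, so the two sets differ by measure $o(1)$.

By Theorem \ref{main}, it remains to show that the $\pi\in\CB$ with $\varepsilon(\pi)=1$ have positive lower density. We choose an invertible $\beta_1\in\fg(F_0\otimes\Q_p)$ and a scalar $x$ in this Lie algebra, supported at $v_0$, such that $\beta_1+x$ is invertible and
\[\eta_{v_0}\big(\det(\beta_1+x)/\det\beta_1\big)=-1.\]
To do so, take $\beta_1$ diagonal in an orthogonal basis. Let its first entry $b_1$ at $v_0$ and the scalar $x$ be much smaller than its other entries, with $(b_1+x)/b_1$ nonzero and not a norm. After multiplying $\beta_1$ and $x$ by a large power of $p$, both lie in $\fg_0^\vee$ and $e_{p^{-m}x}$ comes from a character of $U_{m-r}/U_m$ through the determinant. That character extends to some $\xi\in\Xi_m$.

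Fix $r$ so large that $e_\beta$ and $e_{\beta'}$ are $r$-stable, where $\beta=p^{-m}\beta_1$ and $\beta'=p^{-m}(\beta_1+x)$. Twisting by $\xi$ carries the $e_\beta$-eigenspace of $\CA_m$ onto the $e_{\beta'}$-eigenspace. It preserves $\CB$, and by Proposition \ref{stable} it reverses the root numbers there. Hence the representations in $\CB$ with $\varepsilon(\pi)=1$ contribute to these two eigenspaces together as much as all of $\CB$ contributes to the first. By \eqref{rank}, that dimension is
\[\big(p^{-rdn^2}\varrho/N+o(1)\big)\dim\CA_m.\]
This proves the inequality. The remaining assertions follow, the last by taking $\tau$ to be the idempotent of a maximal ideal of the profinite ring $\TT$.
\end{proof}

\end{document}
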